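\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{problem}[lemma]{Problem}
\newcommand{\db}{\overline{\partial}}
\newcommand{\de}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{{\rm d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cd}{\check{\delta}}

\begin{document}
\title{Critical $\db$ problems in several complex dimensions: integrable connections of finite energy define reflexive sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Koszul--Malgrange problem for non-smooth connections over a complex manifold of dimension $n\geq 2$. Although the scale invariant space is $L^{2n}$, we show that the borderline is $L^4$ in every dimension. An $L^4$ connection with $F^{(0,2)}=0$ defines a coherent reflexive sheaf, and has holomorphic frames away from an analytic set of codimension at least three. For each $p<4$ there are integrable $L^p$ connections with no holomorphic frame on any open set. The positive result also holds for weak connections with square integrable curvature. It follows that weak Hermitian Yang--Mills connections are smooth away from an analytic set of codimension at least three. The main step is a non-abelian version of the cross theorem for separately holomorphic functions.
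\end{abstract}

\section{Introduction}

Let $E$ be a smooth Hermitian vector bundle of rank $m$ over a complex manifold $X$ of dimension $n\geq 2$, equipped with a unitary connection that is not smooth. We want to know whether this connection still determines an object of complex analytic geometry. The question is local, so we may think of $X$ as an open subset of $\C^n$ and of the connection as a form $\om\in L^2_{loc}(X,u(m)\otimes\wedge^1)$ with curvature $F=\ed\om+\om\wedge\om$. Writing $A=\om^{(0,1)}$, we look for maps $S$ into $GL(m,\C)$ with
\begin{equation}\label{frame}
\db S=-AS.
\end{equation}
The connection is called \emph{integrable} if, as distributions,
\begin{equation}\label{int}
F^{(0,2)}=\db A+A\wedge A=0.
\end{equation}
For smooth $\om$, Koszul and Malgrange \cite{KM} proved that \eqref{int} is equivalent to the local solvability of \eqref{frame}. Unitarity is no restriction, since any $A$ is the $(0,1)$ part of $A-A^*$.

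Over a Riemann surface, Sharp \cite{Sharp} showed that $L^2$ just fails to give bounded frames, and found an optimal structural condition which restores them. He asked for an extension of the theory to higher dimensions, and for the borderline spaces there. Scaling suggests $L^{2n}$. For $n=2$, P\u{a}unoiu and Rivi\`ere \cite{PaR} showed that integrable $W^{1,2}$ connections define holomorphic vector bundles. For the theory in H\"older classes, up to the boundary, see Gong \cite{Gong}.

Below the scaling exponent there are two classical results. Uhlenbeck and Yau \cite{UY} proved that a weakly holomorphic $W^{1,2}$ subbundle of a smooth holomorphic bundle is a coherent subsheaf. Bando and Siu \cite{BS} proved that a Hermitian holomorphic bundle with $F\in L^2$, defined and smooth off a closed set of locally finite $\h^{2n-4}$ measure, extends as a reflexive sheaf. In both cases a holomorphic bundle is given on a dense open set from the start.

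Here we assume nothing of the kind. We prove that every integrable $L^4$ connection defines a reflexive coherent sheaf of rank $m$ (Theorem \ref{main}), and that the exponent $4$ cannot be lowered in any dimension (section \ref{opt}). The same theorem covers connections with $L^2$ curvature satisfying a slicing condition like that of Petrache and Rivi\`ere \cite{PeR}. To our knowledge, neither statement was known for $n\geq 3$. In section \ref{app} we give an application to gauge theory.

When $n\geq3$ an $L^4$ connection may have infinite scale invariant norms on every open set, so it is nowhere a small perturbation of $\db$. Its restriction to most complex two-planes is one, however. We argue by induction on $n$. Frames on most hyperplanes in three coordinate directions give a cocycle whose entries are merely measurable in two variables and holomorphic in the others. We split this cocycle by a Newton iteration (Proposition \ref{split}). The resulting frame is then continued into the remaining region, with an estimate.

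Several ideas are borrowed. Slicing combined with separate analyticity is the method of \cite{UY}, and polynomial approximation is the classical route to the cross theorem \cite{Siciak}. Rapid iteration was used for integrability problems by Webster \cite{Webster}. In two dimensions we extend the connection to a global integrable one, an idea from \cite{PaR}. The last step relies on Siu's extension theorem \cite{Siu}, as does \cite{BS}.

\section{Results}

We write $D_r\subset\C$ for the disc of radius $r$ and $D=D_1$. A \emph{line} or \emph{plane} is a complex affine subspace of dimension one or two which, unless stated otherwise, is parallel to the coordinate axes. We say that $\om$ has \emph{finite energy}, with energy density $\mu\in L^1_{loc}$, in either of the following cases.
\begin{itemize}
\item[(I)] $\om\in L^4_{loc}$. We set $\mu=|\om|^4$.
\item[(II)] $F\in L^2_{loc}$, and in every holomorphic chart the following holds for almost every plane: on each relatively compact ball of the plane there is a $W^{1,2}$ map $\gamma$ into $U(m)$ with $\gamma^{-1}\ed\gamma+\gamma^{-1}\om\gamma\in W^{1,2}$. We set $\mu=|F|^2$.
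\end{itemize}
For instance (II) holds when $\om\in W^{1,2}_{loc}$ and $F\in L^2_{loc}$.

Solutions of $\db s+As=0$ need not be distributions. If $m=1$ and $A=\db\psi$ with $\psi\in W^{1,4}$, they are the holomorphic multiples of $e^{-\psi}$, which can be nowhere locally integrable when $n\geq3$. We therefore use the logarithmic regularity that appears in \cite{BS}. A measurable section $s$ is called \emph{holomorphic} if $\phi=\frac12\log(1+|s|^2)$ and $\sigma=e^{-\phi}s$ belong to $W^{1,2}_{loc}$ and
$$\db\sigma+\sigma\,\db\phi+A\sigma=0.$$
For locally bounded $s$ this is the usual notion of a $W^{1,2}$ solution. A \emph{holomorphic frame} is a measurable map $S$ into $GL(m,\C)$ whose columns are holomorphic, and such that the rows of $S^{-1}$ are holomorphic for the dual connection. We measure its distance from $U(m)$ by
$$\Phi(S)=\frac12\log\frac{|S|^2+|S^{-1}|^2}{2m}\geq 0,$$
where $|\cdot|$ is the Hilbert--Schmidt norm. The operator norm is written $\|\cdot\|$.

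\begin{theorem}\label{small}
There exists $r=r(n,m)>0$ with the following property. For each $\delta>0$ there is $\eps>0$ such that any integrable connection of finite energy on $D^n$ with $\int_{D^n}\mu\leq\eps$ has a holomorphic frame $S$ on $D_r^n$ with
$$\int_{D^n_r}\Phi(S)\leq\delta.$$
\end{theorem}

Smallness is required at one scale only, even though there is no monotonicity formula. Our main result is deduced from this.

\begin{theorem}\label{main}
The holomorphic sections of an integrable connection of finite energy on $E\to X$ form a coherent reflexive sheaf $\E$ of rank $m$. There is a holomorphic frame near a point if and only if $\E$ is locally free there. The remaining points thus form an analytic set $\Sigma$ of complex codimension at least three.

If moreover $\mu\in L^{p/4}_{loc}$ with $4\leq p\leq 2n$, then ${\rm codim}\,\Sigma>p/2$. In particular $\Sigma$ is empty when $\om\in L^{2n}_{loc}$.
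\end{theorem}

\begin{remark}\label{sep}
Call $s$ \emph{separately holomorphic} if on almost every line it belongs to $W^{1,1}_{loc}$ and solves $\db s+As=0$. By Lemma \ref{char}, $s$ is holomorphic precisely when it is separately holomorphic and $\log^+|s|\in L^1_{loc}$. In particular $\E$ is a sheaf of $\Oh_X$-modules. This lemma and our other tools are proved in section \ref{tools}, which is independent of the sections before it.
\end{remark}

\section{An application to Hermitian Yang--Mills connections}\label{app}

Tian \cite{Tian} conjectured that the singularities of higher dimensional instantons have real codimension at least six. On a K\"ahler manifold this follows from \cite{BS} for connections with $L^2$ curvature that are already smooth off a closed set of locally finite $\h^{2n-4}$ measure. The next statement assumes no partial regularity, stationarity or approximability. In case (I) it does not even assume that $F$ is a function.

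\begin{theorem}\label{hym}
Let $(X,\kappa)$ be K\"ahler, and let $\om$ be an integrable connection of finite energy with $i\Lambda_\kappa F=\lambda\,{\rm Id}$ as distributions, where $\lambda$ is constant. Then near each point outside the analytic set $\Sigma$, a unitary $W^{1,2}$ change of frame makes $\om$ smooth.
\end{theorem}

\begin{proof}
Let $S$ be a local holomorphic frame. By Lemma \ref{char}, $\phi=\Phi(S)$ and the unit vector $\sigma$ in the direction of $(S,S^{-1})$ belong to $W^{1,2}_{loc}$. The equation gives $\ed\om\wedge\kappa^{n-1}\in L^1_{loc}$. Hence the computation \eqref{bochner}, wedged with $\kappa^{n-1}$, is valid: the product rule is justified by mollifying the bounded map $\sigma$. It gives $\Delta_\kappa\phi\geq-C$, so $\phi$ is locally bounded and $S^{\pm1}\in (L^\infty\cap W^{1,2})_{loc}$.

Put $h=S^*S$. In the frame $S$ the connection form is of type $(1,0)$ and compatible with $h$, so it equals $h^{-1}\de h$. Therefore $i\Lambda_\kappa\db(h^{-1}\de h)=\lambda\,{\rm Id}$ weakly. By \cite[Proposition 1]{BS}, a $W^{1,2}$ solution of this equation with $h^{\pm1}$ bounded is $C^{1,\alpha}$. It is then smooth by Schauder theory. The required change of frame is $Sh^{-1/2}$.
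\end{proof}

\section{Optimality of the exponents}\label{opt}

Below $L^4$, the Serre construction can be performed at a dense set of points.

\begin{theorem}\label{counter}
For each $n\geq2$ there is an integrable connection of rank two on $D^n$ which lies in $L^p$ for all $p<4$ and has no holomorphic frame on any open set.
\end{theorem}

\begin{proof}
It suffices to treat $n=2$ and pull back, since a holomorphic frame restricts to one on almost every plane. Let $x_k=(a_k,b_k)$, $k\geq1$, be distinct and dense in $D^2$. Set
$$w=1+\sum_k\frac{8^{-k}}{|z-x_k|^3},\qquad
\alpha=\sum_k8^{-k}\,\frac{(\bar z_2-\bar b_k)\ed\bar z_1-(\bar z_1-\bar a_k)\ed\bar z_2}{|z-x_k|^4},$$
$$A=\begin{pmatrix}\db\log w&\alpha/w\\0&0\end{pmatrix}.$$
Then $\alpha/w$ is bounded, and $|\nabla\log w|\leq\sum_k2^k\theta(2^k|z-x_k|)$ with $\theta(t)=3/(t+t^4)$. For $1<p<4$ the $k$th term has $L^p$ norm at most $C_p2^{-k(4/p-1)}$, so $A\in L^p$. If the sums are truncated then $\db\alpha=0$ off a finite set and $A\in W^{1,1}$, so \eqref{int} holds. The truncations converge in $L^2$ by dominated convergence. Hence $A$ satisfies \eqref{int}.

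Let $(s_1,s_2)$ be a local holomorphic section. Then $s_2$ is a holomorphic function by Lemma \ref{char}. We claim that $s_2\equiv0$, which rules out frames. If not, we may assume that $s_2=1$ on a small bidisc. Then $f=ws_1$ solves $\db f=-\alpha$ on almost every line. A direct calculation shows that
$$h_1=f+\sum_k\frac{8^{-k}(\bar z_1-\bar a_k)}{(z_2-b_k)|z-x_k|^2},\qquad
h_2=f-\sum_k\frac{8^{-k}(\bar z_2-\bar b_k)}{(z_1-a_k)|z-x_k|^2}$$
are holomorphic on almost every line in the $z_1$ and $z_2$ direction respectively. Moreover $\log^+|h_j|\in L^1_{loc}$ and
\begin{equation}\label{res}
h_1-h_2=\sum_k\frac{8^{-k}}{(z_1-a_k)(z_2-b_k)}.
\end{equation}

For small $\eta>0$ let $K_1=\{|z_1-a_k|\geq\eta2^{-k/2}\text{ for all }k\}$, and define $K_2$ likewise using $b_k$. The series \eqref{res} converges uniformly on $K_1\times K_2$. Each $K_j$ contains all circles about a given centre, except for a set of radii of measure at most $6\eta$.

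After shrinking the bidisc, $M(z_1)=\sup_{z_2}\log^+|h_2|$ is integrable, by subharmonicity. We have $\log^+|h_1|\leq C+M(z_1)$ almost everywhere on $K_1\times K_2$. Averaging the Poisson inequality over circles in $K_1$ shows that, on a smaller bidisc, $h_1$ is essentially bounded on $K_1\times K_2$. By \eqref{res}, so is $h_2$.

Now integrate \eqref{res} against $\ed z_1\wedge\ed z_2$ over a generic concentric torus in this set. By the theorems of Fubini and Cauchy the left side gives zero. The right side gives $(2\pi i)^2\sum8^{-k}$, summed over those $x_k$ in the bidisc enclosed. This is non-zero by density, a contradiction.
\end{proof}

The bounds on $\Sigma$ are attained as well. For $3\leq k\leq n$ let $\pi(z)$ be the orthogonal projection of $\C^k$ onto the span of $\zeta=(z_1,\dots,z_k)$, and let $\om=(2\pi-1)\ed\pi$. Off $\{\zeta=0\}$ this is the direct sum of the Chern connections of the subbundle $\C\zeta$ and of the quotient. Since $|\om|\leq C|\zeta|^{-1}$ and $|\nabla\om|\leq C|\zeta|^{-2}$, it is integrable and lies in $L^p_{loc}$ for all $p<2k$. Its sheaf is the reflexive sheaf $\Oh\oplus(\Oh^k/\Oh\zeta)$, which is singular in codimension exactly $k$.

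\section{Proof of the coherence result, Theorem \ref{main}}

We assume Theorem \ref{small}, and use the following classical facts.
\begin{itemize}
\item[(a)] (Siu \cite{Siu}.) Let $n\geq3$ and $W=(D^2\setminus\overline{D_a^2})\times D^{n-2}$ with $0<a<1$, and let $B\subset D^{n-2}$ be a ball. A holomorphic vector bundle on $W\cup(D^2\times B)$ extends to a coherent reflexive sheaf on $D^n$.
\item[(b)] (Shiffman \cite{Shiffman}.) If $\h^{2n-3}(Y)=0$, then through any point there is a complex two-plane, in some direction, meeting $Y$ in an $\h^1$-null set. Also, closed $\h^{2n-2}$-null sets are removable for holomorphic functions.
\item[(c)] A coherent reflexive sheaf is locally free off an analytic set of codimension at least three. It is locally the kernel of a map of free sheaves, so the removability in (b) applies to its sections.
\item[(d)] (Grauert \cite{Grauert}.) Holomorphic vector bundles on convex domains are trivial.
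\end{itemize}

Let $\Sigma$ be the closed set of points near which there is no holomorphic frame. By Theorem \ref{small} and scaling, each $x\in\Sigma$ satisfies
\begin{equation}\label{conc}
\liminf_{t\to0}\,t^{4-2n}\int_{B_t(x)}\mu>0.
\end{equation}
As $\mu\in L^1_{loc}$, the usual covering argument gives $\h^{2n-4}(\Sigma)=0$. By Lemma \ref{char}, $\E$ is locally free of rank $m$ off $\Sigma$. If $n=2$ we are done, so let $n\geq3$.

Fix a point of $\Sigma$ and take the two-plane given by (b) as the $(z_1,z_2)$ plane. In it, the set $\max(|z_1|,|z_2|)=t$ misses $\Sigma$ for almost every small $t$. After dilating the coordinates we may therefore assume that we are on $D^n$, and that $\Sigma$ misses a set $W$ as in (a).

First, holomorphic sections and frames extend across $\Sigma$. Indeed almost every line misses $\Sigma$, so a section $s$ which is holomorphic off $\Sigma$ is separately holomorphic on $D^n$. The function $\log^+|s|$ is locally integrable on $W$. Applying \eqref{mean} in the variable $z_1$ shows that it is locally integrable on $D^n$. Now use Lemma \ref{char}.

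Next, the projection of $\Sigma$ to $D^{n-2}$ is closed and has measure zero, so it omits a ball $B$. By (a) there is a reflexive sheaf $\F$ on $D^n$ and an isomorphism $\psi:\E\to\F$ over $W\cup(D^2\times B)$. We show that $\psi$ extends to $D^n$.

Let $Z\subset D^{n-1}$ be the projection of $\Sigma\cup{\rm Sing}\,\F$ along $z_1$. It is closed and $\h^{2n-4}$-null, so its complement is connected. For any ball $B'$ in this complement, both sheaves are free on $D\times B'$ by (d). Thus $\psi^{\pm1}$ have Laurent expansions in $a<|z_1|<1$, with coefficients holomorphic on $B'$. If the coefficients of the negative powers vanish on an open subset of $B'$, they vanish on all of it. They do vanish over $D\times B$. By connectedness, $\psi^{\pm1}$ extend to the complement of $D\times Z$.

Since $\h^{2n-2}(D\times Z)=0$, they extend further to $D^n\setminus\Sigma$ by (c). Sections of both sheaves extend uniquely across $\Sigma$, so $\E\cong\F$ on $D^n$. Hence $\E$ is coherent and reflexive.

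Where $\E$ is free, a basis is a holomorphic frame off $\Sigma$, and therefore across $\Sigma$. So $\Sigma={\rm Sing}\,\E$. Finally, if $\mu\in L^{p/4}_{loc}$ then \eqref{conc} and H\"older's inequality give $\liminf t^{p-2n}\int_{B_t(x)}\mu^{p/4}>0$ on $\Sigma$. Thus $\h^{2n-p}(\Sigma)=0$, which is the last assertion. \qed

\section{Proof of the existence of a holomorphic frame, Theorem \ref{small}}

\subsection{A non-abelian cross theorem}

Let $n\geq3$, $z'=(z_4,\dots,z_n)$ and $R=e^9$. Throughout, $(j,k,l)$ runs over the cyclic permutations of $(1,2,3)$. The following is a measurable, non-linear analogue of the vanishing of $H^1(\C^3\setminus\{0\},\Oh)$. The sets $K_j$ may be totally disconnected.

\begin{prop}\label{split}
For each $\delta>0$ there is $\eps>0$ with the following property. Let $K_1,K_2,K_3\subset D$ be measurable sets of area at least $\pi/4$, and put $K=K_1\times K_2\times K_3\times D^{n-3}$. Let $g_{jk}$ be measurable matrix valued functions on
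$$\{z_j\in K_j,\ z_k\in K_k,\ z_l\in D_R,\ z'\in D^{n-3}\},$$
holomorphic in $(z_l,z')$, with $\|g_{jk}-1\|\leq\eps$. Suppose that $g_{12}g_{23}g_{31}=1$ almost everywhere on $K$.

Then there are measurable $h_j$ on $D^n\cap\{z_j\in K_j\}$, holomorphic in all variables except $z_j$, such that $\|h_j-1\|\leq\delta$ and $g_{jk}=h_jh_k^{-1}$ almost everywhere on the common domain.
\end{prop}

\begin{proof}
We work with bounded measurable matrix valued functions on $K$ which are holomorphic in $z'$. In this proof $|f|$ is the essential supremum of $\|f\|$ on $K$, and $C$ denotes absolute constants. We measure analyticity in $z_l$ by
$$[f]_{l,\rho}=\inf\Big\{\sum_{M\geq0}e^{\rho M}|f_M|\ :\ f=\sum_{M\geq0}f_M\Big\},$$
where $f_M$ is required to be a polynomial of degree at most $M$ in $z_l$. These norms are submultiplicative and countably subadditive. Taylor expansion gives $[g_{jk}-1]_{l,8}\leq2\eps$.

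\emph{Step 1: projections.} Fix $M\geq1$. Choose $\psi_0,\dots,\psi_M$ in the unit ball of $L^1(K_l)$ so that $|\det(\int z^a\psi_b)_{0\leq a,b\leq M}|$ is at least half of its supremum. Let $p_0,\dots,p_M$ be the polynomials of degree at most $M$ with $\int p_a\psi_b=\delta_{ab}$. By Cramer's rule $|\int p_a\psi|\leq2$ for every $\psi$ in the unit ball, so $\|p_a\|_{L^\infty(K_l)}\leq2$. Hence
$$P_lf=\sum_ap_a(z_l)\int_{K_l}f\psi_a$$
is a projection onto the polynomials of degree at most $M$ in $z_l$, of norm at most $2(M+1)$. The three projections commute. Writing $Q_l=1-P_l$, we have
\begin{equation}\label{tail}
|Q_lf|\leq CMe^{-\rho M}[f]_{l,\rho}.
\end{equation}

\emph{Step 2: the linear problem in degree $M$.} For triples $b=(b_1,b_2,b_3)$ and $c=(c_{12},c_{23},c_{31})$ put $(\cd b)_{jk}=b_j-b_k$ and $\cd c=c_{12}+c_{23}+c_{31}$. Define $b=B_Mc$ by
$$b_1=Q_1P_2P_3c_{12},\qquad b_2=-P_1P_3c_{12},\qquad b_3=P_1P_2c_{31}.$$
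Then $b_j$ is a polynomial of degree at most $M$ in each of $z_k$ and $z_l$. We compute
\begin{align*}
c_{12}-b_1+b_2&=Q_3c_{12}+Q_1Q_2P_3(\cd c-c_{23}-c_{31}),\\
c_{31}-b_3+b_1&=Q_2c_{31}+Q_1P_2(\cd c-c_{23}-Q_3c_{12}).
\end{align*}
The three components of $c-\cd b$ add up to $\cd c$. Consequently
\begin{equation}\label{lin}
|B_Mc|\leq CM^3|c|,\qquad |c-\cd B_Mc|\leq CM^3\big(|\cd c|+\max|Q_lc_{jk}|\big).
\end{equation}

\emph{Step 3: one Newton step.} Suppose that $g_{jk}=1+c_{jk}$ satisfies the cocycle identity on $K$, and that for some $\rho\in[7,8]$ and some large integer $N$
\begin{equation}\label{hyp}
|c|\leq e^{-\rho N},\qquad [c_{jk}]_{l,\rho}\leq1.
\end{equation}
The cocycle identity gives $|\cd c|\leq Ce^{-2\rho N}$. A single application of $B_{2N}$ would give a quadratic error but would cost half of the analyticity. Instead we raise the degree one unit at a time:
$$b^N=B_Nc,\qquad b^{M+1}=b^M+B_{M+1}(c-\cd b^M)\quad\text{for }N\leq M<2N.$$
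We have $\cd\cd b^M=0$, and $(\cd b^M)_{jk}$ is annihilated by the operator $Q_l$ of degree $M+1$. So the right side of the second inequality in \eqref{lin} is the same for $c-\cd b^M$ as for $c$, and the errors do not accumulate. With \eqref{tail} we obtain, in the above range of degrees,
$$|c-\cd b^M|\leq CN^4e^{-\rho M},\qquad |b^{M+1}-b^M|\leq CN^7e^{-\rho M}.$$
Put $b=b^{2N}$ and $\rho'=\rho-N^{-1/2}$. Summing the increments gives
\begin{equation}\label{bb}
|b|\leq CN^7e^{-\rho N},\qquad [b_j]_{k,\rho'}+[b_j]_{l,\rho'}\leq CN^8e^{-\sqrt N}.
\end{equation}
The new cocycle $1+c'_{jk}=(1+b_j)^{-1}g_{jk}(1+b_k)$ satisfies, for large $N$,
\begin{align*}
|c'|&\leq|c-\cd b|+C(|b|+|c|)^2\leq CN^{14}e^{-2\rho N}\leq e^{-2\rho'N},\\
[c'_{jk}]_{l,\rho'}&\leq[c_{jk}]_{l,\rho}+CN^8e^{-\sqrt N}.
\end{align*}

\emph{Step 4: iteration.} Take $N_0$ large, $\eps=e^{-8N_0}$, $N_\nu=2^\nu N_0$, $\rho_0=8$ and $\rho_{\nu+1}=\rho_\nu-N_\nu^{-1/2}$. The sums $\sum N_\nu^{-1/2}$ and $\sum N_\nu^8e^{-\sqrt{N_\nu}}$ are small. Hence $\rho_\nu\geq7$, and \eqref{hyp} holds with $(N_\nu,\rho_\nu)$ at every stage. Let $b_{j,\nu}$ be the successive corrections.

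A compact set of area at least $\pi/4$ has logarithmic capacity at least $1/2$. The Bernstein--Walsh inequality (see \cite{Ransford} for both facts) therefore gives $\sup_D|p|\leq4^{\deg p}\|p\|_{L^\infty(K_l)}$ for any polynomial $p$. Applying this in $z_k$ and $z_l$, and using \eqref{bb}, we find that on $D^n\cap\{z_j\in K_j\}$
$$\|b_{j,\nu}\|\leq C\,4^{4N_\nu}N_\nu^7e^{-7N_\nu}\leq CN_\nu^7e^{-N_\nu}.$$
So $h_j=(1+b_{j,0})(1+b_{j,1})\cdots$ converges uniformly there, and $\|h_j-1\|\leq\delta$ if $N_0$ is large. By construction $h_j^{-1}g_{jk}h_k=1$ almost everywhere on $K$. The identity theorem in $z_l$ completes the proof.
\end{proof}

\subsection{The induction}

The coordinates are now fixed, and (II) is only used for planes in these coordinates. In this form the hypotheses of Theorem \ref{small} pass to almost every coordinate hyperplane, by Fubini's theorem.

The case $n=2$ is Theorem \ref{two}. In case (II) it is applied after Uhlenbeck's theorem \cite{Uhl}: a $W^{1,2}$ connection on the four-ball with $\|F\|_{L^2}$ small has a unitary gauge in which $\|\om\|_{L^4}\leq C\|F\|_{L^2}$. Note that $\Phi$ is unchanged by unitary factors.

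Let $n\geq3$ and assume the theorem in dimension $n-1$. After scaling, the connection is defined on $D_L^n$ with $L=4R/r(n-1,m)$, and has energy at most $\eps$. We write $o(1)$ for quantities which tend to zero with $\eps$, uniformly in everything else. We will find a holomorphic frame on $D^n_{1/8}$ with $\int\Phi(S)=o(1)$.

\emph{Step 1: frames on hyperplanes.} For $j=1,2,3$ there is a set $K_j\subset D$, with $|D\setminus K_j|\leq\sqrt\eps$, such that for $c\in K_j$ the hyperplane $\{z_j=c\}$ satisfies the hypotheses and has energy at most $\sqrt\eps$. By induction it carries a holomorphic frame $S_j$ on $D^{n-1}_{4R}$ with $\int\Phi(S_j)=o(1)$. We choose $S_j$ jointly measurable.\footnote{Here and in Step 4 a map is chosen on almost every slice, subject to a Borel condition on the pair (parameter, map), where maps carry the Polish topology of convergence in measure. The Jankov--von Neumann theorem \cite{Kechris} gives a choice which is Lebesgue measurable in the parameter. Such a choice has a jointly measurable representative.}

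\emph{Step 2: the transition functions are almost unitary.} Let $k\in\{1,2,3\}$ be different from $j$. Apply \eqref{mean} to $\Phi(S_j)$ in the variable $z_k$, and integrate over the other $n-2$ variables. As $\tau$ is concave, we get
$$\int_{D_{4R}^{n-2}}\Phi(S_j)=o(1)\quad\text{for almost every }(z_j,z_k)\in K_j\times D.$$
The bound is uniform in $(z_j,z_k)$, and this is what allows us to work on a product set.

Singular value decomposition shows that $\log^+\|S^{\pm1}\|\leq C(\Phi(S)+\Phi(S)^{1/2})$. Put $g_{jk}=S_j^{-1}S_k$. For almost every $(z_j,z_k)\in K_j\times K_k$ we then have $\int_{D_{4R}^{n-2}}\log^+\|g_{jk}^{\pm1}\|=o(1)$, and $g_{jk}^{\pm1}$ are holomorphic in the remaining variables by Lemma \ref{char}. Plurisubharmonicity gives $\|g_{jk}^{\pm1}\|\leq1+o(1)$ on $D_{2R}^{n-2}$. Holomorphic maps into $U(m)$ are constant, so Montel's theorem yields
$$g_{jk}=u_{jk}(z_j,z_k)+o(1)\quad\text{on }D_R^{n-2}.$$
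Here $u_{jk}$ is the unitary polar factor of $g_{jk}$ at the centre.

\emph{Step 3: gluing.} We have $u_{12}u_{23}u_{31}=1+o(1)$ almost everywhere. For generic $(a_1,a_3)\in K_1\times K_3$ set
$$u_1(z_1)=u_{31}(a_3,z_1)^{-1},\quad u_2(z_2)=u_{23}(z_2,a_3),\quad u_3(z_3)=u_{31}(z_3,a_1)u_1(a_1).$$
The approximate cocycle identity at $z_3=a_3$ gives $u_1^{-1}u_{12}u_2=1+o(1)$. At $z_1=a_1$ it then gives $u_2^{-1}u_{23}u_3=1+o(1)$, and the third relation follows from these two.

Replacing $S_j$ by $S_ju_j$, we may thus assume that $g_{jk}=1+o(1)$. Proposition \ref{split} provides $h_j=1+o(1)$ with $S_jh_j=S_kh_k$ on the overlaps. This defines a map $S$ on
$$Y=D^n\cap\big(\{z_1\in K_1\}\cup\{z_2\in K_2\}\big),\qquad\text{with}\quad\int_Y\Phi(S)=o(1).$$
It is a holomorphic frame on almost every hyperplane of these two families.

\emph{Step 4: filling in.} Almost every plane $\Pi$ in the $(z_1,z_2)$ directions carries a frame $S_\Pi$ on $D^2$, however large its energy may be (section \ref{slices}). The entries of $S_\Pi^{-1}S$ and of its inverse satisfy the hypotheses of Lemma \ref{cross} on $Y\cap\Pi$. They extend holomorphically to $D^2_{1/2}$, where they remain mutually inverse. This extends $S$ measurably to $D^2_{1/2}\times D^{n-2}$, as a holomorphic frame on almost every such plane. We apply Lemma \ref{crossest}, rescaled to $D^2_{1/2}$, on each of these planes and integrate:
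$$\int_{D^n_{1/8}}\Phi(S)\leq C\int_Y\Phi(S)+C\tau(\eps)=o(1).$$

It remains to check the equation in a direction $z_q$ with $q\geq3$. Take a generic plane $\Pi'$ in the $(z_1,z_q)$ directions. On it, $S_{\Pi'}^{-1}S$ and its inverse are holomorphic in $z_1\in D_{1/2}$ for almost every $z_q$, and holomorphic in $z_q$ for almost every $z_1\in K_1$. By Lemma \ref{cross}, rescaled, they are holomorphic on $D^2_{1/4}$. Thus $S^{\pm1}$ are separately holomorphic on $D^n_{1/8}$, and $S$ is a holomorphic frame by Lemma \ref{char}. \qed

\section{A few remarks}

Theorem \ref{small} has content even for smooth connections, as an a priori estimate. It says that a Hermitian holomorphic bundle on $D^n$ with small Yang--Mills energy has a holomorphic frame which is nearly unitary on average. No bound on $\Lambda F$ or on any Morrey norm is needed.

Boundedness of the frames is a separate matter, as the rank one example shows. The proof of Theorem \ref{hym} gives locally bounded frames off $\Sigma$ as soon as $\Lambda_\kappa F\in L^q_{loc}$ for some $q>n$.

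We have not been able to decide the following.

\begin{problem}
Does Theorem \ref{main} hold for every integrable $\om\in L^2$ with $F\in L^2$, without the slicing condition in (II)?
\end{problem}

\section{Estimates on lines and planes}\label{tools}

\subsection{Two complex dimensions}

\begin{theorem}\label{two}
There exist $\eps,t>0$ with the following property. If $A$ solves \eqref{int} on the ball $B_1\subset\C^2$ and $\|A\|_{L^4}\leq\eps$, then \eqref{frame} has an invertible solution on $B_t$ with $\|S^{\pm1}-1\|_{W^{1,3}(B_t)}\leq C\|A\|_{L^4}$.
\end{theorem}

\begin{proof}
Below, ``small'' means at most $C\|A\|_{L^4}$. Let $T=\db^*\square^{-1}$ on $\C^2$, so that $\db T+T\db=1$. For $1<s<4$ it maps $L^s$ to $L^{4s/(4-s)}$, and $\nabla T$ is bounded on $L^s$. Put $p=24/7$.

Take $\chi\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$. By the contraction principle,
$$b=-T\big(\db\chi\wedge A-\chi A\wedge A+\tilde A\wedge\tilde A\big),\qquad\tilde A=\chi A+b,$$
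has a small solution $b\in L^p\cap L^4(\C^2)$. As $(0,2)$ is the top degree, $\tilde A$ solves \eqref{int} on all of $\C^2$. Likewise $g=1-T(\tilde Ag)$ has a solution with $g-1$ small in $L^{24}$ and $\nabla g$ small in $L^p$. The error $G=\db g+\tilde Ag\in L^p$ satisfies
\begin{equation}\label{err}
G=T\db(\tilde Ag)=-T(\tilde A\wedge G),
\end{equation}
so $\|G\|_{L^p}\leq C\eps\|G\|_{L^p}$ and $G=0$. In the same way we solve $\db g'=g'\tilde A$. The function $g'g-1$ is entire and lies in $L^{12}+L^{24}$, so $g'=g^{-1}$.

On $B_{1/2}$ we have the elliptic system
$$\db^*b=0,\qquad\db b=-A\wedge b-b\wedge\tilde A.$$
For a cut-off function $\zeta$ supported there, it gives $\zeta b=f+\mathcal L(\zeta b)$. Here $f$ is a Riesz-type potential of terms bounded by $|\nabla\zeta||b|$, and is small in $L^4\cap L^{24}$. The linear map $\mathcal Lb'=-T(A\wedge b'+b'\wedge\tilde A)$, with $A$ extended by zero, has norm at most $C\eps$ on both $L^4$ and $L^{24}$. Hence $b$ is small in $L^{24}(B_{1/4})$. On that ball the transformed connection
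$$A'=g^{-1}\db g+g^{-1}Ag=-g^{-1}bg$$
is integrable and small in $L^8$.

Now repeat the construction with $A'$ in place of $A$. This time $\db b$ and $\db g^{\pm1}$ are small in $L^6$ on an interior ball. So $b$ and $g^{\pm1}-1$ are small in $W^{1,6}\subset L^\infty$ on a smaller ball $B$, and the resulting connection $A''$ is small in $L^\infty(B)$.

By H\"ormander's theorem \cite{Hor}, the canonical solution operators on $B$ are bounded on $L^2$ and satisfy $\db T+T\db=1$ on $(0,1)$ forms in the domain of $\db$. With these operators we solve $g=1-T(A''g)$ in $L^2(B)$. As in \eqref{err} we get $\db g=-A''g$. Interior estimates make $g-1$ small in $W^{1,6}$ on a smaller ball. The product of the three changes of frame is the required $S$.
\end{proof}

\subsection{Holomorphic sections on slices}\label{slices}

Let $\om$ be integrable and of finite energy. On almost every plane $\Pi$ it is integrable and locally in $L^4$, after a unitary change of frame $\gamma$ in case (II). The $L^4$ norm is scale invariant on $\Pi$, so Theorem \ref{two} gives a frame $\gamma S$ near every point. Any two such frames differ by a holomorphic matrix. By Grauert's theorem \cite{Grauert} they combine to a single frame $S_\Pi$ on any bidisc in $\Pi\cap X$.

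On almost every line in $\Pi$ we have $S_\Pi^{\pm1}\in(L^\infty\cap W^{1,2})_{loc}$. On such a line the $W^{1,1}_{loc}$ solutions of $\db s+As=0$ are exactly the maps $S_\Pi f$ with $f$ holomorphic. In what follows, all lines and planes are of these kinds, and solutions on a plane are the maps $S_\Pi f$.

Let $v$ be either $(1,s)$ or $(S,S^{-1})/\sqrt{2m}$, where $s$ is a solution or $S$ is a frame on a line or plane. Then $v$ solves the $\db$ equation for the induced unitary connection, which we still call $\om$, and $|v|\geq1$. Put $\phi=\log|v|\geq0$ and $\sigma=v/|v|$. Locally both are in $W^{1,3}$, after applying $\gamma$.

Let $\beta$ be the component of $(\ed+\om)\sigma$ orthogonal to $\sigma$. The equation says that $\beta$ has type $(1,0)$ and that $\sigma^*(\ed+\om)\sigma=\de\phi-\db\phi$. Applying $\ed$ gives, in case (II),
\begin{equation}\label{bochner}
2i\de\db\phi=i\beta^T\wedge\bar\beta-i\sigma^*F\sigma.
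\end{equation}
In case (I) we leave the derivative on $\sigma^*\om\sigma$. The right side is then
$$i\beta_0^T\wedge\bar\beta_0-i\,\ed(\sigma^*\om\sigma),$$
where $\beta_0=\beta+O(|\om|)$ is the component of $\ed\sigma$ orthogonal to $\sigma$. In both cases we obtain, as currents,
\begin{equation}\label{psh}
2i\de\db\phi\geq\tfrac i2\beta^T\wedge\bar\beta-C\mu^{1/2}\,i\de\db|z|^2+(\ed\xi)^{(1,1)},\qquad|\xi|\leq C\mu^{1/4},
\end{equation}
for a real one-form $\xi$.

Put $\tau(t)=t^{1/4}+t^{1/2}$. On a disc in a line we have $\mu^{1/2}\in L^2$ and $\xi\in L^4$, so the last two terms of \eqref{psh} have potentials bounded by $C\tau(\int\mu)$. Up to such an error $\phi$ is subharmonic. Hence for $t_1<t_2<t_3$
\begin{equation}\label{mean}
\sup_{D_{t_1}}\phi\leq C\int_{D_{t_3}\setminus D_{t_2}}\phi+C\tau\Big(\int_{D_{t_3}}\mu\Big),
\end{equation}
where $C$ depends only on $m$ and the radii.

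\begin{lemma}\label{char}
A section $s$ is holomorphic if and only if it is separately holomorphic and $\log^+|s|\in L^1_{loc}$. For either choice of $v$ above, if $v$ is separately holomorphic and $\phi\in L^1_{loc}$, then $\phi,\sigma\in W^{1,2}_{loc}$. When $\om=0$, holomorphic sections are holomorphic in the usual sense. In general, if $S$ is a holomorphic frame then the holomorphic sections are the maps $Sf$ with $f\in\Oh^m$.
\end{lemma}

\begin{proof}
If $s$ is holomorphic then on almost every line $e^\phi\in W^{1,q}_{loc}$ for all $q<2$, by Trudinger's inequality. So $s$ is separately holomorphic, and clearly $\log^+|s|\in L^1_{loc}$.

Conversely, let $v$ be separately holomorphic with $\phi\in L^1_{loc}$. Apply \eqref{mean} in each variable in turn. Locally this gives $\phi\leq C\int\phi+\Psi$ almost everywhere, where $\Psi$ is a sum of partial integrals of the functions $\tau(\int\mu\,|\ed z_j|^2)$. These functions lie in $L^2$, so $\phi\in L^2_{loc}$. Testing \eqref{psh} on a line with $\zeta^2(1+\phi)$, for a cut-off function $\zeta$, gives
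$$\int\zeta^2(|\ed\phi|^2+|\beta|^2)\leq C_\zeta\int_{{\rm supp}\,\zeta}(1+\phi^2+\mu).$$
Also $|\ed\sigma|\leq C(|\beta|+|\ed\phi|+|\om|)$. Integrating over the lines in each direction, we get $\phi,\sigma\in W^{1,2}_{loc}$, and the equation holds almost everywhere.

If $\om=0$ then $\Psi=0$, so $s$ is locally bounded and is a distributional solution of $\db s=0$. The last assertion follows by applying this to $S^{-1}s$.
\end{proof}

\subsection{Crosses}

For measurable $K_1,K_2\subset D$ let $Y=(K_1\times D)\cup(D\times K_2)$. The cross theorem of Siciak \cite{Siciak}, in the form given in \cite{JP}, is the following statement. If the $K_j$ are locally regular, with regularised relative extremal functions $\varpi_j$ in $D$, then every separately holomorphic function on $Y$ extends holomorphically to $\{\varpi_1(z_1)+\varpi_2(z_2)<1\}$. We need an almost everywhere version.

\begin{lemma}\label{cross}
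Suppose that $|D\setminus K_j|<\pi/8$. Let $f$ be measurable on $Y$, holomorphic in $z_2$ for almost every $z_1\in K_1$, and holomorphic in $z_1$ for almost every $z_2\in K_2$, in each case up to a null set in the line. Then $f$ agrees almost everywhere on $Y\cap D^2_{1/2}$ with a holomorphic function on $D^2_{1/2}$.
\end{lemma}

\begin{proof}
Let $f_j:K_j\to\Oh(D)$ be the two measurable families of holomorphic representatives. By Lusin's theorem, almost all of $K_j$ is a countable union of compact sets on which $f_j$ is continuous. We may take each compact set to be the support of the Lebesgue measure restricted to it. On a product of two such sets, $f_1$ and $f_2$ define continuous functions which agree almost everywhere, hence everywhere.

After discarding null sets we may therefore assume that $f$ is separately holomorphic on $Y$, and that every point of $K_j$ is a density point. Since $\varpi_j=0$ almost everywhere on $K_j$, the sub-mean value inequality shows that $\varpi_j<1/2$ on $D_{1/2}$. The same argument in small discs shows that $K_j$ is locally regular. Now apply the cross theorem.
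\end{proof}

The cross theorem gives no bound on sections, because we have no control of $S_\Pi$ when $\Pi$ has large energy. The next estimate makes no reference to a frame.

\begin{lemma}\label{crossest}
There is $\eta>0$ such that if $|D\setminus K_j|\leq\eta$ for $j=1,2$, and $\phi$ is as in section \ref{slices} on the bidisc $D^2$ of a plane, then
$$\int_{D^2_{1/4}}\phi\leq C\int_Y\phi+C\tau\Big(\int_{D^2}\mu\Big).$$
\end{lemma}

\begin{proof}
Define on $D^2$
$$u(z)=|z|^2-\frac2\pi\sum_{j=1}^2\int_{D\setminus K_j}\log|z_j-w|\,|\ed w|^2,$$
the integrals being taken with respect to area. Then $\|u-|z|^2\|_{C^1}\leq C\eta^{1/2}$. Moreover
$$\de\db u=\sum_j1_{K_j}(z_j)\,\ed z_j\wedge\ed\bar z_j$$
is bounded and vanishes off $Y$.

Take $0\leq\chi\in C_c^\infty(\frac18,\frac78)$ equal to one on $[\frac14,\frac34]$, and put $\Theta=\chi(u)\,i\de u\wedge\db u$. For small $\eta$ this positive form has compact support in $D^2$. Mollifying $u$, one checks that
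$$\de\Theta=-\chi(u)\,\de u\wedge i\de\db u,\qquad
i\de\db\Theta=-\big(\chi'(u)\,i\de u\wedge\db u+\chi(u)\,i\de\db u\big)\wedge i\de\db u.$$
Both are bounded and vanish off $Y$. Hence the positive form $\Theta'=(2-|z|^2)\Theta$ has bounded differential, and
$$i\de\db\Theta'=-i\de\db|z|^2\wedge\Theta+O(1_Y).$$
Testing \eqref{psh} with mollifications of $\Theta'$ and passing to the limit gives
$$\int\phi\,\chi(u)|\de u|^2\leq C\int_Y\phi+C\int_{D^2}(\mu^{1/2}+\mu^{1/4}).$$
For small $\eta$, the weight $\chi(u)|\de u|^2$ is bounded below on $\{\frac13\leq|z|^2\leq\frac23\}$. This set contains $\{\frac35<|z_1|<\frac34,\ |z_2|<\frac14\}$. We conclude by applying \eqref{mean} in $z_1$ and integrating in $z_2$.
\end{proof}

\end{document}
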